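\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbb X}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\lf}{\mathfrak l}
\newcommand{\cc}{\mathfrak c}
\newcommand{\oo}{\mathfrak o}
\newcommand{\bn}{\mathbf n}
\newcommand{\bo}{\bar{\mathbf n}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bw}{\mathbf w}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}
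\newcommand{\vph}{\varphi}
\newcommand{\bs}{\backslash}
\newcommand{\ol}{\overline}

\begin{document}
\title[Rankin--Selberg $L$-functions in thin families]{The second moment of $\mathrm{GL}(2)\times\mathrm{GL}(2)$ Rankin--Selberg $L$-functions over thin families of newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any cuspidal representation $\pi_0$ of $\PGL_2$ over a number field. We evaluate, with a power saving, the harmonic second moment of $L(1/2,\pi\otimes\pi_0)$ over the $\pi$ of conductor exactly $\q$, and over subfamilies of size as small as $N(\q)^{2/3+\eps}$ defined by twisted local root numbers. There is no auxiliary weight at $\q$, and holomorphic forms of every even weight are included. For the full family we prove square-root cancellation unconditionally on average over $\q$, and we show that square-root cancellation for every $\q$ would imply cases of the Ramanujan conjecture.
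\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction to the problem}
Fix a number field $F$ and a cuspidal automorphic representation $\pi_0$ of $\PGL_2$ over $F$, of arbitrary conductor $\cc$. Let $\q$ be an integral ideal prime to $\cc$, and let $\rr^3\mid\q$. A generic automorphic representation $\pi$ of $\PGL_2$ of conductor $\q$ has an invariant $u(\pi)\in(\oo/\rr)^\times$, characterised by
\begin{equation}\label{eq:u}
\epsilon(\tfrac12,\pi_v\otimes\chi,\psi_v)=\chi\big(u(\pi)\varpi_v^{v(\q)}\big)\,\epsilon(\tfrac12,\pi_v,\psi_v)
\end{equation}
for all $v\mid\rr$ and all characters $\chi$ of $F_v^\times$ trivial on $1+\rr\oo_v$; see Lemma \ref{lem:type}. We study the families
\[
\F(\q,\rr,u)=\{\pi\ \text{generic of conductor exactly }\q:\ u(\pi)=u\}.
\]
When the archimedean parameters are bounded, such a family has Plancherel volume about $N(\q/\rr)$. For $\rr=\oo$ it consists of all newforms of level $\q$. Here is a simplified form of our result.

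\begin{theorem*}
Let $\rr$ be squarefull, possibly $\rr=\oo$. Let $\ell(\pi)$ be the squared norm of the normalised newform of $\pi$, and let $h_\infty$ be a fixed archimedean test function as in Section \ref{sec:weight}. Then
\[
\frac1{N(\q/\rr)}\int_{\F(\q,\rr,u)}\frac{\Lambda(\frac12,\pi\otimes\pi_0)^2}{\ell(\pi)}h_\infty(\pi)\,d\mu_{\rm aut}(\pi)
=P(\log N(\q))+O\big(N(\q)^\eps N(\q/\rr^3)^{-1/2+\theta}\big).
\]
Here $P$ is an explicit polynomial of degree at most $3$, independent of $u$, with coefficients bounded by a power of $\log\log N(\q)$, and $\theta\le 7/64$ is an exponent towards the Ramanujan conjecture.
\end{theorem*}

Theorem \ref{thm:main} gives the full statement, for all $\rr$ and with a Hecke twist.

The closest earlier result is that of Dobrowolski \cite[Theorem 1]{Dob}, which has relative error $N(\q)^{-1/2+\theta+\eps}$. He averages over all $\pi$ that are spherical at infinity and have conductor dividing $\q$. The average carries a weight $J_\q(\pi)$ produced by the proof, and he assumes that $\pi_0$ is everywhere unramified and that $\q$ is prime to the different. The case $\rr=\oo$ above removes this weight and these two assumptions, separates the conductors and admits holomorphic forms, with the same error term. The main gain is the range of $\rr$: the family may shrink from size $N(\q)$ to $N(\q)^{2/3+\delta}$, for any $\delta>0$, and a power saving remains. At the end of this range one obtains the Weyl bound (Corollary \ref{cor:weyl}).

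Square-root cancellation in \cite{Dob} is conditional on the Ramanujan conjecture. The same is true of the analogue for $\mathrm{GL}(n)$, $n>2$, due to Dobrowolski, Jana and Nunes \cite{DJN}. Theorem \ref{thm:error} shows that for the family of newforms this hypothesis can be dropped on average over $\q$. It also shows that a bound for every $\q$ forces the corresponding Ramanujan bound for the cusp forms that occur in the error term.

Over $\Q$, for holomorphic newforms, Kowalski, Michel and VanderKam \cite{KMV} obtained relative error $q^{-1/12+\eps}$ at prime level $q$. \c{C}i\c{c}ek and Hamieh \cite{CH} treat powers of a fixed prime and save at most $q^{1/4}$. Theorem \ref{thm:main} gives $q^{-25/64+\eps}$ for all levels prime to $\cc$ and all even weights. Trace formulae for small local families were developed by Hu \cite{Hu} and by Hu, Petrow and Young \cite{HPY}. Upper bounds for moments over such families led to Weyl bounds in cubic level, by Miao and Zhang \cite{MZ} for triple products over $\Q$ and by Yang \cite{Yang} for standard $L$-functions over number fields. We are not aware of an earlier asymptotic formula for the present moment over such families.

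The method starts from the period identity of Venkatesh \cite{Ven} and Michel--Venkatesh \cite{MV}, also used in \cite{Zac,Dob,HY}. The regularisation comes from \cite{MV}, and the extraction of four main terms from it follows \cite{Dob}. The exponent $2/3$ is the non-archimedean counterpart of the spectral window in \cite{BJN}.

\subsection{Overview of the proof}
For $\vph,\vph'\in\pi_0$ and Eisenstein series $E,E'$ we compute $\langle\vph E,\vph'E'\rangle$ in two ways. The spectral expansion is a second moment. Pairing $\vph\ol{\vph'}$ with $E\ol{E'}$ instead gives a degenerate term and a regularised term. All our vectors are combinations of translates of fixed vectors, and there are three ingredients.

First, the regularised product of $E$ with a translate $g\ol{E'}$ has $L^2$-norm $O(\|g\|^\eps)$ (Proposition \ref{prop:reg}). This lets us insert test measures that just fail to be integrable, such as the one selecting weight $2$.

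Second, the characteristic function of the local family is written exactly in terms of such translates (Proposition \ref{prop:local}). At $v\mid\rr$ the family is detected by a character of a compact open subgroup, which exists because $\rr^3\mid\q$.

Third, at $v\mid\rr$ the resulting operators are Gauss sums with about $N(\rr\oo_v)$ terms. A computation in $\PGL_2(\oo/\p^i)$ shows that they cost only a bounded factor (Lemma \ref{lem:gauss}). The saving then comes from the decay of matrix coefficients (Lemma \ref{lem:decay}).

\section{Notation and Preliminaries}
\subsection{Notations}
Let $\oo$, $\A$ and $D$ be the ring of integers, the adeles and the absolute discriminant of $F$. Let $\psi$ be the standard character of $F\bs\A$ and $\partial$ a finite idele generating the different. Put $\psi_v(x)=\psi(x/\partial_v)$; this has conductor $\oo_v$ for every finite $v$. In local arguments we drop $v$ and write $\varpi$ for a fixed uniformiser, $p=N(\p)$, $U_0=\oo^\times$ and $U_j=1+\p^j$. The group $U_0$ has volume $1$.

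The ideal $\lf$ is prime to $\q\cc$, and $q,r,l$ are the norms of $\q,\rr,\lf$. We write $\Lambda=\prod_{v\le\infty}L_v$, with no power of the conductor. Implied constants may depend on $F$, $\pi_0$, $h_\infty$ and $\eps$, but those in exponents do not depend on $\eps$.

\subsection{Matrix groups}
Let $G=\PGL_2$, with upper triangular subgroup $B$, unipotent subgroup $\mathrm N$ and standard maximal compact subgroup $K$. Put $\X=G(F)\bs G(\A)$ and
\[
\bn(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad
\bo(x)=\begin{pmatrix}1&\\x&1\end{pmatrix},\quad
\ba(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\quad
\bw=\begin{pmatrix}&1\\-1&\end{pmatrix}.
\]
In the coordinates $\bn(t)\ba(y)k$ we use the measure $dt\,|y|^{-1}d^\times y\,dk$, where $K$ and $F\bs\A$ have volume $1$. Let $H(\bn(t)\ba(y)k)=|y|$ and $\|g\|=\max_{k\in K}H(kg)$. Then
\begin{equation}\label{eq:height}
\|g\|^{-1}\le\frac{H(xg)}{H(x)}\le\|g\|,\qquad \int_KH(kg)\,dk=1,\qquad H(\bw\bn(t)x)H(x)\le1.
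\end{equation}

At a finite place, $e_j^+$ and $e_j^-$ denote averaging over $\bn(\p^j)$ and $\bo(\p^j)$. Label by $j\in\mathbb Z$ the vertex $\ba(\varpi^{-j})K$ of the tree $G/K$, and let $K[i,j]$ be the group fixing the vertices $i$ and $j$. Thus $K[0,n]=K_0(\p^n)$, and
\begin{equation}\label{eq:iwahori}
K[i,j]=\bn(\p^{-i})\,\ba(U_0)\,\bo(\p^j)\qquad(i<j).
\end{equation}
The translates of a spherical vector $x$ in an unramified representation $\sigma$ are indexed by the vertices; put $x^{(j)}=\ba(\varpi^{-j})x$. Averaging over the $p+1$ neighbours of a vertex acts by $\rho_\sigma=p^{1/2}\lambda_\sigma(\p)/(p+1)$. In particular
\begin{equation}\label{eq:hecke}
e^+_{-1}x=p^{-1/2}\lambda_\sigma(\p)x^{(1)}-p^{-1}x^{(2)}.
\end{equation}

\subsection{Automorphic representations}
Let $L^2_0(\X)$ be the orthogonal complement of the one-dimensional representations. Its spectral measure $d\mu_{\rm aut}$ is counting measure on the cuspidal part. Let $\widehat G_v^\theta$ be the set of irreducible unitary representations of $G(F_v)$ that are tempered, or complementary with exponent at most $\theta$. We fix $\theta\le7/64$ such that all local components of $L^2_0(\X)$ lie in these sets \cite{BB}.

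The tensor square of a member of $\widehat G_v^\theta$ is tempered. So \cite{CHH} gives, for a finite set of places $S$, any unitary representation of $G(F_S)$ with local components in the $\widehat G_v^\theta$, and vectors whose $K$-spans have dimension at most $d$,
\begin{equation}\label{eq:CHH}
|\langle gx,y\rangle|\le O(1)^{|S|}\,d\,\|g\|^{-1/5}\|x\|\|y\|.
\end{equation}
For cuspidal $\sigma$ of analytic conductor $C(\sigma)$ we use Iwaniec's bounds, in the form of \cite{Bru}:
\begin{equation}\label{eq:iwaniec}
\sum_{N(\mathfrak a)\le Y}\frac{|\lambda_\sigma(\mathfrak a)|^2}{N(\mathfrak a)}\ll(YC(\sigma))^\eps,\qquad L(1,\sigma,\mathrm{Ad})\ll C(\sigma)^\eps.
\end{equation}

\subsection{Eisenstein series}
Let $\I(s)$ be the space of smooth $f$ with $f(\bn(t)\ba(y)g)=|y|^{1/2+s}f(g)$. We write $\Eis(f)(x)=\sum_{\gamma\in B(F)\bs G(F)}f(\gamma x)$, continued meromorphically in $s$; see \cite{GJ} and \cite[\S4.1]{MV}. Its constant term is $f+Mf$, where $M:\I(s)\to\I(-s)$ is the standard intertwiner. Its only pole in $\Re s\ge0$ is at $s=1/2$, with constant residue. We have $M=D^{-2s}\prod_vM_v^*$, where $M_v^*$ is $\gamma(2s,1,\psi_v)$ times the local intertwining integral for the $\psi_v$-self-dual measure. Euler products are always understood by analytic continuation.

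\subsection{Whittaker model}
We realise $\pi\in\widehat G_v^\theta$ in its $\psi_v$-Whittaker model, with $\|W\|^2=\int|W(\ba(y))|^2d^\times y$. Let $W^\circ$ be the newvector if $v$ is finite, and the spherical or lowest weight vector if $v$ is infinite. It is normalised by $\int W^\circ(\ba(y))|y|^{s-1/2}d^\times y=L(s,\pi)$. For the other archimedean types, $W^\circ$ may be any non-zero vector.

Globally put $W_\vph(g)=\int_{F\bs\A}\vph(\bn(t)\ba(\partial^{-1})g)\psi(-t)\,dt$. Let $\vph_\pi\in\pi$ have Whittaker function $\prod_vW_v^\circ$, and set $\ell(\pi)=\|\vph_\pi\|^2$. Then $1/\ell(\pi)$ is the usual harmonic weight.

The Whittaker--Plancherel formula \cite[\S2.14]{BP} states that
\begin{equation}\label{eq:WP}
\int_{\mathrm N\bs G}\Phi\ol{\Phi'}=\int\sum_{W}\Big(\int_{\mathrm N\bs G}\Phi\ol W\Big)\ol{\Big(\int_{\mathrm N\bs G}\Phi'\ol W\Big)}\,d\mu_v(\pi)
\end{equation}
for $\psi_v$-equivariant Harish-Chandra Schwartz functions $\Phi,\Phi'$. Here $W$ runs over an orthonormal basis of the tempered representation $\pi$, and $\mu_v$ is a multiple of Plancherel measure. For finite $v$ it is $\zeta_v(1)$ times the Plancherel measure attached to $\operatorname{vol}K=1$.

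\subsection{Rankin--Selberg $L$-function}
For $\xi=W\otimes f\in\pi_{0,v}\otimes\I_v(s)$ and $W'\in\pi$ put $\Psi(\xi,W')=\int_{\mathrm N\bs G}Wf\ol{W'}$. For $\pi\in\widehat G_v^\theta$ this converges when $\Re s>-1/4$. We use the unfolding identity and the local functional equation \cite{Jac}:
\begin{gather}
\int_\X\vph\,\Eis(f)\,\ol{\vph'}=D^{s-1/2}\prod_v\Psi(W_{\vph,v}\otimes f_v,W_{\vph',v}),\label{eq:unfold}\\
\Psi(W\otimes M_v^*f,W')=\gamma(\tfrac12+s,\pi\otimes\pi_0,\psi_v)\,\Psi(W\otimes f,W').\label{eq:LFE}
\end{gather}
For small complex $z,w$ we abbreviate
\[
\LL_v(\pi)=L_v(\tfrac12+z,\pi\otimes\pi_0)L_v(\tfrac12+w,\pi\otimes\pi_0)\,\|W^\circ\|^{-2}.
\]

\subsection{Spectral weight}\label{sec:weight}
We allow $h_\infty=\prod_{v\mid\infty}h_v$, where each $h_v$ is of one of two kinds.
\begin{itemize}
\item The place $v$ is real, and $h_v$ is the characteristic function of the discrete series of some even weight $k\ge2$.
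\item The function $h_v$ is supported on spherical representations and is the spherical transform of a finite bi-$K$-invariant complex measure. The choice $h_v=1$ on the spherical dual, which is that of \cite{Dob}, is included.
\end{itemize}
For finite $v\nmid\q$ let $h_v(\pi)$ be $\lambda_\pi(\lf\oo_v)$ if $\pi$ is unramified, and $0$ otherwise. For $v\mid\q$ write $n=v(\q)$ and $m=v(\rr)$. Let $h_v$ be the characteristic function of the set $\F_v$ of $\pi$ with conductor $\p^n$ and $u(\pi)\equiv u\bmod\p^m$. Put
\[
Z(z,w)=\prod_v\int h_v\LL_v\,d\mu_v,\qquad Q=D^2N(\q\cc).
\]
For $v\nmid\q\lf\cc\infty$ the local factor of $Z$ is, by \eqref{eq:WP},
\begin{equation}\label{eq:Zv}
\frac{\zeta_v(1+2z)\zeta_v(1+2w)L_v(1+z+w,\pi_0\otimes\pi_0)}{\zeta_v(2+2z+2w)}.
\end{equation}
Finally let $\q^\flat=\prod_{v\mid\q}\p^{n^\flat}$, where
\[
n^\flat=n-3m\quad(m\ne1),\qquad n^\flat=\max(n-4,0)\quad(m=1).
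\]
So $\q^\flat=\q/\rr^3$ if $\rr$ is squarefull or prime to $\q/\rr^3$.

\subsection{Main Theorems}
\begin{theorem}\label{thm:main}
Let $\pi_0$ be any cuspidal representation of $\PGL_2$ over $F$, of conductor $\cc$. Let $\q,\lf,\cc$ be pairwise coprime, $\rr^3\mid\q$ and $u\in(\oo/\rr)^\times$. Then
\begin{multline*}
\int_{\F(\q,\rr,u)}\frac{\Lambda(\frac12,\pi\otimes\pi_0)^2}{\ell(\pi)}\lambda_\pi(\lf)h_\infty(\pi)\,d\mu_{\rm aut}(\pi)\\
=D\lim_{z,w\to0}\sum_{\pm,\pm}Q^{\pm z\pm w}Z(\pm z,\pm w)+\E,
\end{multline*}
where
\[
\E\ll(ql)^\eps\,l^{1/2}\,\frac qr\,N(\q^\flat)^{-1/2+\theta}.
\]
Suppose that $\lf=\oo$ and that each $h_v$ is non-negative and non-zero. Then, as $q\to\infty$, the main term is a cubic polynomial in $\log q$, independent of $u$, whose coefficients are $\ll\frac qr(\log\log q)^{O(1)}$ and whose leading coefficient is $\gg\frac qr(\log\log q)^{-O(1)}$.
\end{theorem}

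\begin{theorem}\label{thm:error}
Let $\E(\q)$ be the error term for $\rr=\lf=\oo$.
\begin{enumerate}
\item[(i)] Unconditionally, $\sum_{N(\q)\le X,\,(\q,\cc)=1}|\E(\q)|\ll X^{3/2+\eps}$.
\item[(ii)] Let $\pi_0$ be spherical at all places, and let $h_v=1$ on the spherical dual for $v\mid\infty$. Let $\sigma_0$ be a cuspidal representation of $\PGL_2$, spherical at all places, with $L(\frac12,\sigma_0)L(\frac12,\sigma_0\otimes\mathrm{Ad}\,\pi_0)\ne0$. If $\E(\q)\ll q^{1/2+\delta}$ for all $\q$, then $\delta\ge0$, and at every prime $\p$ the Satake parameters of $\sigma_0$ have modulus at most $N(\p)^\delta$.
\end{enumerate}
\end{theorem}

For $F=\Q$ there are infinitely many such $\sigma_0$ \cite{Li}. In that case, therefore, no bound for all $\q$ can have an exponent below $1/2$.

\begin{corollary}\label{cor:weyl}
Let $\pi$ be a cuspidal representation of $\PGL_2$ of conductor $\q$ prime to $\cc$. Suppose that its archimedean components are spherical or discrete series, with parameters bounded by $T$. If $\rr^3\mid\q$, then $L(\frac12,\pi\otimes\pi_0)\ll_Tq^\eps(q/r)^{1/2}$. This is the Weyl bound $q^{1/3+\eps}$ when $\q$ is a cube or a power of a fixed prime.
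\end{corollary}

\begin{remark}
Eisenstein series contribute to the moment only if $\q$ is a square and every archimedean $h_v$ is spherical. Summing the case $\rr=\oo$ over the divisors of $\q$ gives the harmonic moment over the family of \cite{Dob}, with weight identically $1$ at $\q$.
\end{remark}

\begin{remark}
At the endpoint $\q=\rr^3$ we prove only an upper bound, and no asymptotic formula. The loss in $n^\flat$ for $m=1$ comes from the quadratic character of the residue field, and we have not removed it.
\end{remark}

\section{Proof of the Main Theorem}
\subsection{Set-up}
Let $\eps$ be small, and let $|z|=\eps$ and $|w|=2\eps$. Enlarging $\theta$ if necessary, we assume $\theta\ge2\eps$.

We fix $K$-finite vectors $W_0\in\pi_{0,v}$ and $f_z\in\I_v(z)$, holomorphic in $z$ near $0$ and independent of $\q$ and $\lf$. We require that $\xi_0=W_0\otimes f_z$ satisfies
\begin{equation}\label{eq:test}
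\Psi(\xi_0,W^\circ)=L_v(\tfrac12+z,\pi\otimes\pi_0)
\end{equation}
for all spherical $\pi$, or for the chosen discrete series if $h_v$ is of that kind. The choices are as follows.
\begin{itemize}
\item For $v\nmid\cc\infty$, take spherical vectors with $W_0(1)=1$ and $f_z(1)=\zeta_v(1+2z)$.
\item For $v\mid\cc$, take the newvector, and let $f_z|_K$ be a multiple of the characteristic function of $K_0(\cc)$.
\item For $v\mid\infty$ and spherical $h_v$, take the archimedean newform and the Godement section of \cite{Hum}. Their Rankin--Selberg integral against every spherical $W^\circ$ is the $L$-factor, and they are spherical if $\pi_{0,v}$ is.
\item For a discrete series, choose $W_0$ of pure weight with $\int W_0\ol{W^\circ}(\ba(y))|y|^{-1/2}d^\times y\ne0$. This is possible because the Kirillov model contains $C_c^\infty(\mathbb R^\times)$. Take $f_z$ of the complementary weight and rescale it by a holomorphic function of $z$.
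\end{itemize}
Let $\vph_0$ and $f_z$ also denote the resulting global vectors. A prime on $\xi$ indicates that $z$ is replaced by $\bar w$.

\subsection{Calculations on the spectral side}
For $\pi\in\widehat G_v^\theta$ define the equivariant map $\xi\mapsto\Pi\xi\in\pi$ by $\langle\Pi\xi,W\rangle=\Psi(\xi,W)$, and put
\[
J[\xi,\xi'](\pi)=\langle\Pi\xi,\Pi\xi'\rangle.
\]
For a collection $J=(J_v)$ with $J_v=h_v\LL_v$ for almost all $v$, put
\[
\mathcal S(J)=D^{z+w-1}\int\frac1{\ell(\pi)}\prod_v\|W_v^\circ\|^2J_v(\pi_v)\,d\mu_{\rm aut}(\pi).
\]
Suppose that $J_v=J[W_{\vph,v}\otimes f_v,W_{\vph',v}\otimes f'_v]$, with $\vph,\vph'\in\pi_0$, $f\in\I(z)$ and $f'\in\I(\bar w)$. The function $\vph\,\Eis(f)$ decays rapidly and lies in $L_0^2(\X)$. Parseval's identity and \eqref{eq:unfold} give
\begin{equation}\label{eq:spec}
\mathcal S(J)=\langle\vph\,\Eis(f),\vph'\,\Eis(f')\rangle.
\end{equation}

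For a measure $\nu$ on $G$ write $\|\nu\|_\eps=\int\|g\|^{-\eps}d|\nu|$. At the places $v\nmid\q$ there are measures $\nu_v$ with
\begin{equation}\label{eq:nu}
h_v\LL_v=\int J[g\xi_0,\xi_0']\,d\nu_v(g),\qquad\prod_{v\nmid\q}\|\nu_v\|_\eps\ll l^{1/2+\eps}.
\end{equation}
By \eqref{eq:test}, it suffices that $\nu_v$ acts as $h_v(\pi)$ times the projection onto $W^\circ$. For finite $v$ take the normalised Hecke operator, which for $v\nmid\lf\cc$ may be replaced by the Dirac mass. For spherical archimedean $h_v$ take the defining measure.

For a discrete series take the conjugate of the normalised matrix coefficient of $W^\circ$, times the formal degree. It is $O(\|g\|^{-k/2})$ and $\operatorname{vol}\{\|g\|\le t\}\ll t$, so $\|\nu_v\|_\eps<\infty$ even for $k=2$. The matrix coefficients of this discrete series can be integrated against those of any $\pi\in\widehat G_v^\theta$. So Schur orthogonality applies and gives the required projection.

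\subsection{Calculations on the period side}
For $f\in\I(z)$ and $f''\in\I(w)$ define the regularised product
\[
R(f,f'')=\Eis(f)\Eis(f'')-\sum_{a,b\in\{0,1\}}\Eis(M^af\cdot M^bf'').
\]
It is bilinear and $G(\A)$-equivariant. With $\gamma_v(s)=\gamma(\frac12+s,\pi\otimes\pi_0,\psi_v)$, put
\[
\mathcal D(J)=\sum_{a,b\in\{0,1\}}D^{z+w-4az-4bw}\prod_v\int J_v\,\gamma_v(z)^a\gamma_v(w)^b\,d\mu_v,\qquad\mathcal R(J)=\mathcal S(J)-\mathcal D(J).
\]
In the situation of \eqref{eq:spec}, Proposition \ref{prop:deg}(i) gives
\begin{equation}\label{eq:period}
\mathcal R(J)=\int_\X\vph\ol{\vph'}\,R(f,\ol{f'}).
\end{equation}

To use this at $v\mid\q$ we regroup the four vectors. Put
\[
J(W\otimes\ol{W'},f\otimes\ol{f'})=J[W\otimes f,W'\otimes f'],
\]
and extend this to a $G(F_v)$-invariant bilinear map. Call
\[
\alpha=g_1W_0\otimes\ol{g_2W_0},\qquad\beta=g_3f_z\otimes\ol{g_4f_{\bar w}}
\]
\emph{elementary}. They are fixed by $K_\alpha=g_1Kg_1^{-1}\cap g_2Kg_2^{-1}$ and by the analogous group $K_\beta$. For $T$ in the group ring $\mathbb C[G(F_v)]$, let $\|T\|_{\alpha,\beta}$ be the supremum of $|\langle Tx,y\rangle|$ over $\sigma\in\widehat G_v^\theta$ and vectors $x\in\sigma^{K_\alpha}$, $y\in\sigma^{K_\beta}$ of norm at most $1$.

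We say that a function has \emph{cost} at most $c$ if it is a finite sum $\sum_kJ(T_k\alpha_k,\beta_k)$, with $\alpha_k,\beta_k$ elementary and $\sum_k\|T_k\|_{\alpha_k,\beta_k}\le c$. We also require that the norms of all group elements involved, and the total mass of the $T_k$, are at most $p^{O(n)}$.

\subsection{Proof of the Theorem}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J^*=(h_v\LL_v)_v$. The function $D(Q/D)^{z+w}\mathcal S(J^*)$ is holomorphic near the origin, where it equals the moment. Together with Proposition \ref{prop:deg}(ii), this shows that
\begin{equation}\label{eq:mean}
\E\ \text{ is the mean of }\ D(Q/D)^{z+w}\mathcal R(J^*)\ \text{ over }|z|=\eps,\ |w|=2\eps.
\end{equation}

By Proposition \ref{prop:local}, $h_v\LL_v=p^{n-m-n(z+w)}(J_v+J_v')$ for $v\mid\q$. Expand the product over $v\mid\q$ into $O(q^\eps)$ pieces. Fix one piece, and let $S_0$ be the set of places where $J_v$ is chosen. Let $c\gg q^{-1}$ be the product of the cost bounds of Proposition \ref{prop:local} over $S_0$, and let $\nu=\prod_{v\notin S_0}\nu_v$. Then
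\begin{equation}\label{eq:total}
c\,\|\nu\|_\eps\ll(ql)^\eps l^{1/2}N(\q^\flat)^{-1/2+\theta}.
\end{equation}
For $g$ in the support of $\nu$, let $J_g$ have components $J_v$ on $S_0$ and $J[g_v\xi_0,\xi_0']$ elsewhere. We bound $\mathcal R(J_g)$ in two ways.

By \eqref{eq:period}, $\mathcal R(J_g)$ is a sum of terms $\langle TA,B\rangle$ with $T=\bigotimes_{v\in S_0}T_v$. Here $A$ is a product of translates of $\vph_0$ and $\ol{\vph_0}$, so $\|A\|_2\ll1$. The function $\ol B$ is a regularised product, so by Proposition \ref{prop:reg} it lies in $L^2_0(\X)$ and has norm $\ll(q\|g\|)^{O(\eps)}$. Since $A$ and $B$ are fixed by the groups $K_\alpha$ and $K_\beta$, the definition of cost gives
\begin{equation}\label{eq:first}
\mathcal R(J_g)\ll c\,(q\|g\|)^{O(\eps)}.
\end{equation}

Next expand each $T_v$ into group elements. By \eqref{eq:spec}, $\mathcal S(J_g)$ becomes a combination, of total mass $q^{O(1)}$, of matrix coefficients $\langle g\Theta,\Theta'\rangle$ of $L_0^2(\X)$. The norms of $\Theta,\Theta'$ and the dimensions of their $K$-spans are $\ll q^{O(1)}$. By \eqref{eq:degloc} below, the factors of $\mathcal D(J_g)$ at $\q\lf\cc\infty$ are matrix coefficients of the same kind in the tempered representation $L^2(\mathrm N\bs G,\psi_v)$. Hence \eqref{eq:CHH} gives
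\begin{equation}\label{eq:second}
|\mathcal S(J_g)|+|\mathcal D(J_g)|\ll(ql)^{O(1)}\|g\|^{-1/5}.
\end{equation}
We may apply \eqref{eq:CHH} to each $\pi$ and then use Cauchy--Schwarz, so \eqref{eq:second} holds with absolute values inside the spectral integrals. By Fubini's theorem, the piece contributes $\frac qr\,q^{-z-w}\int\mathcal R(J_g)\,d\nu(g)$ to $\mathcal R(J^*)$.

Use \eqref{eq:first} for $\|g\|\le(ql)^C$ and \eqref{eq:second} otherwise, with $C$ large and independent of $\eps$. This gives $\mathcal R(J_g)\ll c\,(ql)^{O(\eps)}\|g\|^{-\eps}$. Now \eqref{eq:total} and \eqref{eq:mean} give the bound for $\E$. The assertion about the main term is Proposition \ref{prop:deg}(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
Take $\lf=\oo$ and $u=u(\pi)$. For $v\mid\infty$ let $h_v$ be the characteristic function of the spherical dual or of the discrete series $\pi_v$. The central values are real, so the integrand is non-negative, and the moment is $\ll q^{1+\eps}/r$. Drop all terms but $\pi$, and use $\ell(\pi)\ll_Tq^\eps$, which follows from \eqref{eq:iwaniec}.
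\end{proof}

\section{Degenerate term}
\begin{proposition}\label{prop:deg}
\begin{enumerate}
\item[(i)] In the situation of \eqref{eq:spec},
\[
\mathcal D(J)=\sum_{a,b}\int_\X\vph\ol{\vph'}\,\Eis(M^af\cdot\ol{M^bf'}).
\]
\item[(ii)] We have $(Q/D)^{z+w}\mathcal D(J^*)=\sum_{\pm,\pm}Q^{\pm z\pm w}Z(\pm z,\pm w)$. This is holomorphic in a neighbourhood of the origin that does not depend on $\q$ or $\lf$.
\item[(iii)] The last assertion of Theorem \ref{thm:main} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The section $M^af\cdot\ol{M^bf'}$ lies in $\I(\frac12+z+w-2az-2bw)$. By \eqref{eq:unfold} and the factorisation of $M$, the $(a,b)$ term on the right is
\begin{equation}\label{eq:degloc}
D^{z+w-4az-4bw}\prod_v\int_{\mathrm N\bs G}\big(W_{\vph,v}\,M_v^{*a}f_v\big)\ol{\big(W_{\vph',v}\,M_v^{*b}f'_v\big)}.
\end{equation}
Both functions in brackets are $O(|y|^{3/4})$ at $\ba(y)k$ as $y\to0$, and they decay rapidly as $y\to\infty$. The same holds for their derivatives. So \eqref{eq:WP} applies, and \eqref{eq:LFE} gives the claim.

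(ii) On the support of $h_v$ we have
\[
\gamma_v(z)=N(\q\cc\oo_v)^{-2z}\,\frac{L_v(\frac12-z,\pi\otimes\pi_0)}{L_v(\frac12+z,\pi\otimes\pi_0)},
\]
with the first factor omitted for $v\mid\infty$. Indeed the root number is $1$. If one factor is a principal series $\mu\boxplus\mu^{-1}$, it equals $\mu^2(-1)$. For two discrete series of even weights $k\ge k'$, it equals $i^{2k}$. This proves the formula.

By \eqref{eq:Zv}, $Y(z,w)=4zw(z+w)Z(z,w)$ is holomorphic near the origin. So the sum has at most simple poles along $z=0$, $w=0$ and $z=\pm w$. It is even in each variable and symmetric, hence invariant under the reflection in each of these four lines. So it has no poles.

(iii) The value of the sum at the origin is a cubic polynomial in $\log Q$. Its coefficients are fixed linear combinations of the Taylor coefficients of $Y$ of degree at most $3$. The leading one is
\[
\frac{Y(0,0)}6\cdot\frac{2(z+w)^2-2(z-w)^2}{4zw}=\frac{Y(0,0)}3.
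\]
The Plancherel integral of the multiplicity of a character of a compact open subgroup is the inverse of the volume of that subgroup. So newform theory \cite{Cas} and Lemma \ref{lem:type} give
\[
\frac{\mu_v(\F_v)}{\zeta_v(1)}=\begin{cases}p-1&n=1,\\p^2-p-1&n=2,\\p^n(1-p^{-1})(1-p^{-2})&n\ge3,\ m=0,\\p^{n-m}(1-p^{-2})&m\ge1.\end{cases}
\]
For $n\ge2$ we have $\LL_v=1$ on $\F_v$. For $n=1$, $\F_v$ consists of the two unramified twists of the Steinberg representation. Hence, for $|z|,|w|\le\eta$ with $\eta$ small, $Y$ is a fixed function, positive at the origin, times
\[
\frac qr\prod_{v\mid\q}\Big(1+O\big((1+|\lambda_{\pi_0}(\p)|^2)p^{-1+2\eta}\big)\Big).
\]
At the origin each factor is positive and bounded away from $0$.

Take $\eta=1/\log\log q$. By Rankin--Selberg theory, the $O$-terms with $p\le(\log q)^2$ sum to $O(\log\log\log q)$. The remaining $O(\log q)$ terms sum to $O(1)$, because $\theta\le7/64$. So the product is at most $(\log\log q)^{O(1)}$, and at the origin it is at least $(\log\log q)^{-O(1)}$. Cauchy's estimates finish the proof.
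\end{proof}

\section{Regularised term}
\begin{proposition}\label{prop:reg}
Let $f=f_z$ and $f''=\ol{f_{\bar w}}$. For every $g\in G(\A)$, the function $R(f,gf'')$ lies in $L^2_0(\X)$ and has norm $\ll\|g\|^{4\eps}$.
\end{proposition}

\begin{proof}
Put $\mathrm{ht}(x)=\max_{\gamma\in G(F)}H(\gamma x)$. By reduction theory $\mathrm{ht}\gg1$, and $\mathrm{ht}^a\in L^2(\X)$ for $a<1/2$. Fix a smooth function $\kappa$ with values in $[0,1]$, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. Put $\phi=(f+Mf)\kappa(H)$, and write $\Eis(f)=\Eis(\phi)+E_0$.

By \eqref{eq:height}, the sum defining $\Eis(\phi)(x)$ has at most one non-zero term. We have $\Eis(\phi)\ll\mathrm{ht}^{1/2+2\eps}$ and $E_0\ll\mathrm{ht}^{-1}$. Define $\phi''$ and $E_0''$ in the same way from $f''$. Then
\[
\Eis(f)\cdot g\Eis(f'')=E_0\cdot g\Eis(f'')+\Eis(\phi)\cdot gE_0''+\Omega+\Eis(\phi\cdot g\phi''),
\]
where $\Omega(x)=\sum_{\gamma\ne\gamma'}\phi(\gamma x)\phi''(\gamma'xg)$.

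\emph{The first two terms.} We have $E_0(x)\ll\mathrm{ht}(x)^{-3\eps}\le\|g\|^{3\eps}\mathrm{ht}(xg)^{-3\eps}$. So the first term is $\ll\|g\|^{3\eps}\mathrm{ht}(xg)^{1/2-\eps}$, and its norm is $\ll\|g\|^{3\eps}$. The second term is symmetric.

\emph{The term $\Omega$.} This sum also has at most one non-zero term. Put $\mathbb Y=\mathrm N(\A)B(F)\bs G(\A)$. Unfolding and the Bruhat decomposition give
\[
\|\Omega\|_2^2=\int_{\mathbb Y}|\phi''(xg)|^2\int_\A|\phi(\bw\bn(t)x)|^2\,dt\,dx.
\]
Since $|\phi|^2\ll H^{1+4\eps}$, the inner integral is bounded by a convergent intertwining integral, and so is $\ll H(x)^{-4\eps}$. By \eqref{eq:height} it vanishes unless $H(x)\le1$. On the support of the integrand we therefore have $1\le H(xg)\le\|g\|$ and $H(x)\ge\|g\|^{-1}$. Hence
\[
\|\Omega\|_2^2\ll\|g\|^{4\eps}\int_1^{\|g\|}y^{1+4\eps}\frac{dy}{y^2}\ll\|g\|^{8\eps}.
\]

\emph{The last term.} Put $\eta(x)=\kappa(H(x))\kappa(H(xg))$. Then $\phi\cdot g\phi''$ is the sum of the four functions $\Phi\eta$, where $\Phi=M^af\cdot gM^bf''\in\I(s_0)$ and $s_0=\frac12\pm z\pm w\ne\frac12$.

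Let $\Phi_s\in\I(s)$ be the Mellin transform of $\Phi\eta$ in the variable $|y|$. It converges for $\Re s>\Re s_0$ and decays rapidly on vertical lines. Its only pole is at $s_0$, with residue $\Phi$. For $\Re s<\Re s_0$ it is the Mellin transform of $\Phi(\eta-1)$. Mellin inversion and a contour shift give
\[
\Eis(\Phi\eta)=\Eis(\Phi)+\text{constant}+\frac1{2\pi i}\int_{(0)}\Eis(\Phi_s)\,ds.
\]
By the Plancherel theorem for the continuous spectrum, the squared norm of the integral is $\ll\int_{\mathbb Y}|\Phi|^2(1-\eta)^2$.

This integrand vanishes unless $H(x)\le2$ or $H(xg)\le2$. In the first region write $x=\ba(t)k$ with $|t|=y\le2$. Then $|\Phi(x)|^2\ll y^{2-8\eps}\|g\|^{4\eps}H(kg)$. By \eqref{eq:height} this region contributes $\ll\|g\|^{4\eps}\int_0^2y^{-8\eps}dy\ll\|g\|^{4\eps}$. The second region is treated in the same way after substituting $xg^{-1}$ for $x$.

Thus $R(f,gf'')$ is a constant plus a function of norm $\ll\|g\|^{4\eps}$. It remains to show that it is orthogonal to $\chi\circ\det$ whenever $\chi^2=1$. Fix a finite place $v\nmid\cc$ and vary the components of the two sections at $v$. The integral against $\chi\circ\det$ is then a $\chi_v$-equivariant pairing of the irreducible representations $\I_v(z)$ and $\I_v(w)$. It vanishes because $z\pm w$ are small and non-zero.
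\end{proof}

\section{Local spectral weight}
Throughout this section $v\mid\q$, so $W_0$ and $f_z$ are spherical. Put $\xi=W_0\otimes f_z^{(n)}$, which is fixed by $K[0,n]$.

\begin{proposition}\label{prop:local}
We have $h_v\LL_v=p^{n-m-n(z+w)}(J_v+J_v')$, where $J_v$ has cost $O(n^3p^{-n^\flat(1/2-\theta)})$. If $n\ge2$ then $J_v'=0$. If $n=1$ then $J_v=(1+p^{-1})^2J[\xi,\xi']$ and
\[
J_v'=\int J[g\xi_0,\xi_0']\,d\nu_v(g),\qquad\|\nu_v\|_\eps\ll p^{-1+2\theta}.
\]
\end{proposition}

\subsection{The local families}
Let $m\ge1$ and $n\ge3m$, and let
\[
\Gamma=\Big\{\begin{pmatrix}a&b\\c&d\end{pmatrix}:\ a,d\in U_m,\ b\in\p^{-m},\ c\in\p^{n-m}\Big\}.
\]
Since $n-2m\ge m$, this is a group. The map to $(b,c)\in\p^{-m}/\oo\times\p^{n-m}/\p^n$ is a homomorphism, with kernel inside $K[0,n]$. The characters of the quotient are $\vartheta_{s,t}=\psi_v(sb-tc\varpi^{-n})$ with $s,t\in\oo/\p^m$.

For $(n,m)=(3,1)$ and unit $s,t$ these are the affine generic characters of \cite{GR}. Identities like \eqref{eq:u} belong to the theory of stability of $\epsilon$-factors; see \cite{DH}. We give a direct proof in the range that we need.

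\begin{lemma}\label{lem:type}
Let $\pi$ be an irreducible generic representation of $G(F_v)$. It contains some $\vartheta_{s,t}$ with $s,t$ units if and only if its conductor is $\p^n$. In that case there is a unique class $u(\pi)$ such that, for units $s,t$, the character $\vartheta_{s,t}$ occurs exactly when $st=u(\pi)^{-1}$. The eigenspace is spanned by the Kirillov function $1_{sU_m}$, and \eqref{eq:u} holds.
\end{lemma}

\begin{proof}
An eigenvector is supported on $s+\p^m$ and invariant under $U_m$. So it is a multiple of $1_{sU_m}$. For a unit $y$, the element $\ba(y)$ carries $\vartheta_{s,t}$-eigenvectors to $\vartheta_{s/y,ty}$-eigenvectors. If an eigenvector exists, summing over $y$ shows that $1_{U_0}$ is fixed by $K[0,n]$ and killed by $e^-_{n-1}$. By newform theory, $1_{U_0}$ is fixed by $K[0,\max(c,2)]$ when $\pi$ has conductor $\p^c$. As $n\ge3$, this forces $c=n$.

Conversely let $c=n$. The newvector $1_{U_0}$ is killed by $e^+_{-1}$ and by $e^-_{n-1}$. So it is a sum of eigenvectors with $s,t$ units. The component belonging to $s$ is $1_{sU_m}$, and it determines $t$. The action of $\ba(y)$ shows that $st$ is constant; call it $u^{-1}$.

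The element $\omega=\ba(u^{-1}\varpi^{-n})\bw$ normalises $\Gamma$ and $\vartheta_{1,1/u}$. Hence $\bw1_{U_m}$ is a multiple of $1_{u^{-1}\varpi^{-n}U_m}$. If $\chi$ is trivial on $U_m$ then $L(s,\pi\otimes\chi)=1$, since $n>2m$. The local functional equation, applied to $1_{U_m}$, now gives \eqref{eq:u}.
\end{proof}

\subsection{Two operator bounds}
For a character $\chi$ of $U_0$, let $c(\chi)$ be the least $j\ge0$ with $\chi|_{U_j}=1$. A \emph{$\chi$-vector} is a vector on which $\ba(U_0)$ acts by $\chi$.

\begin{lemma}\label{lem:decay}
Let $x,y$ be $\chi$-vectors in $\sigma\in\widehat G_v^\theta$, fixed by $\bo(\p^j)$ and $\bn(\p^{-k})$ respectively. With $d=\max(0,k-j+c(\chi^2))$,
\[
|\langle x,y\rangle|\ll(1+d)\,p^{-d(1/2-\theta)}\|x\|\|y\|.
\]
\end{lemma}

\begin{proof}
We may assume $d\ge1$. Write $c=c(\chi^2)$, and extend $\chi$ by $\chi(\varpi)=1$.

If $c=0$, we twist $\sigma$ and assume $\chi=1$. Replacing $x,y$ by $e^+_{1-j}x$, $e^-_{k+1}y$ does not change the inner product. By \eqref{eq:iwahori} the new vectors are fixed by the Iwahori subgroups $K[j-1,j]$ and $K[k,k+1]$. If they are non-zero, $\sigma$ is unramified or an unramified twist of the Steinberg representation. In the second case the normalised matrix coefficient has modulus $p^{-d-1}$.

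In the first case, $x$ is a combination of the unit spherical vectors at $j-1,j$, and $y$ of those at $k,k+1$. The coefficients are $O(\|x\|)$ and $O(\|y\|)$, because $|\rho_\sigma|\le0.95$. By Macdonald's formula, the spherical function at distance $d$ is $O((1+d)p^{-d(1/2-\theta)})$. This gives the bound.

If $c\ge1$, we may likewise replace $x,y$ by $e^+_{c-j}x$, $e^-_{k+c}y$. These transform under $K[j-c,j]$ and $K[k,k+c]$ by the character $g\mapsto\chi(\det g)\chi^{-2}(g_{22})$. If they are non-zero, $\sigma\otimes\chi^{-1}$ has the same conductor $\p^c$ as its central character. It is therefore $\mu\boxplus\mu^{-1}\chi^{-2}$ with $\mu$ unramified, and $\mu$ is unitary because $\chi^2$ is ramified. Our vectors are multiples of the translates of the newvector $\mu(t)|t|^{1/2}1_\oo(t)$ by $\ba(\varpi^{c-j})$ and $\ba(\varpi^{-k})$. Their normalised inner product has modulus $p^{-d/2}$.
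\end{proof}

For odd $p$, squaring is bijective on $U_j$ for $j\ge1$. In general $U_j^2=U_{j+v(2)}$ for $j>v(2)$. Hence
\begin{equation}\label{eq:square}
p^{\,c(\chi)-c(\chi^2)}\ll_F1\quad\text{unless $p$ is odd and $\chi$ has order $2$.}
\end{equation}
Put $\mathcal G_0=1$ and $\mathcal G_i=\sum_{t\in U_0/U_i}\psi_v(-t\varpi^{-i})\ba(t)$ for $i\ge1$.

\begin{lemma}\label{lem:gauss}
Let $x$ be a vector in a unitary representation, fixed by $K\cap\bn(\varpi^{-i})K\bn(-\varpi^{-i})$. Put $x^*=e^+_{-i}\mathcal G_ix$. Then $\mathcal G_ix$ and $x^*$ are fixed by $\bo(\p^{2i})$, and
\[
\|x^*\|\ll_F\|x\|.
\]
Moreover $x^*$ is a sum of $\chi$-vectors with $c(\chi)\le i$, and with $c(\chi)=i$ if $i\ge2$. The same holds with $\psi_v$ replaced by its conjugate.
\end{lemma}

\begin{proof}
Assume $i\ge1$ and conjugate by $\ba(\varpi^i)$. Then $x$ is fixed by the elements of $K$ that fix $0,1\in\mathbb P^1(\oo/\p^i)$. In particular it is fixed by the principal congruence subgroup of level $\p^i$, which gives the invariance claim. We may work in an irreducible representation of $\bar G=\PGL_2(\oo/\p^i)$, with $x$ fixed by the torus
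\[
\mathrm T=\{\ba(t)\bo(t-1):t\in U_0/U_i\}.
\]
Let $e_{\mathrm T}$ be averaging over $\mathrm T$, and $e_\chi$ the projector for the character $\bn(b)\ba(t)\mapsto\chi(t)$ of $B(\oo/\p^i)$. Then $x^*=\sum_\chi g(\chi)e_\chi x$, where $g(\chi)$ is a Gauss sum. It has modulus $p^{i/2}$ if $c(\chi)=i$. Otherwise it vanishes, except that $g(1)=-1$ when $i=1$. So it suffices to prove
\begin{equation}\label{eq:bessel}
\sum_{c(\chi)=i}\|e_\chi x\|^2\ll p^{-i}\|x\|^2.
\end{equation}

Let $y\in\oo/\p^i$ have valuation $j\le i$. Conjugation by $\bo(y)$ fixes $\ba(t)$ for $t\in U_{i-j}$. It sends $\left(\begin{smallmatrix}t&b\\&1\end{smallmatrix}\right)$ to $\left(\begin{smallmatrix}1&b\\&t\end{smallmatrix}\right)$ when $t=1+by\in U_j$. Therefore
\begin{equation}\label{eq:mackey}
e_{\chi'}\bo(y)e_\chi\ne0\quad\Longrightarrow\quad\chi'=\chi\text{ on }U_{i-j},\quad\chi'=\chi^{-1}\text{ on }U_j.
\end{equation}

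Suppose that $c(\chi)=i$, that $e_\chi\ne0$, and that $\chi$ is not the exception in \eqref{eq:square}. The $\bo(y)$ represent all double cosets of the Borel subgroup. So, by irreducibility, any $\chi'$ with $e_{\chi'}\ne0$ satisfies the conclusion of \eqref{eq:mackey} for some $j$. Then $\max(j,i-j)\ge c(\chi^2)$, and $\chi'$ agrees with $\chi$ or $\chi^{-1}$ on $U_{i-c(\chi^2)}$. By \eqref{eq:square}, the sum \eqref{eq:bessel} has $O(1)$ non-zero terms. Taking $\chi'=\chi$ in \eqref{eq:mackey} gives
\[
\|e_\chi e_{\mathrm T}\|^2=\|e_\chi e_{\mathrm T}e_\chi\|\le\frac{\#\{t:v(t-1)\ge c(\chi^2)\}}{|\mathrm T|}\ll p^{-i}.
\]

It remains to treat $p$ odd, $i=1$ and $\chi$ of order $2$. The representation is then a constituent of $\mathbb C[\mathbb P^1(\oo/\p)]\otimes(\chi\circ\det)$. The constituent $\chi\circ\det$ has no $\mathrm T$-fixed vector. In the other one, the image of $e_\chi$ is spanned by $\delta_\infty-\frac1{p+1}$, of squared norm $p/(p+1)$. Its $\mathrm T$-average is $e_{\mathrm T}\delta_\infty$. This has squared norm $1/(p-1)$, since $\infty$ has trivial stabiliser in $\mathrm T$. This proves \eqref{eq:bessel}.
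\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Let $k\in K$ have lower left entry of valuation $j$. Then
\[
f_z^{(n)}(k)=\zeta_v(1+2z)\,p^{(2\min(j,n)-n)(1/2+z)}.
\]
So $f_z^{(n)}|_K$ is $p^{n(1/2+z)}1_{K[0,n]}$ plus a $K[0,n-1]$-invariant function. If $\pi$ has conductor $\p^n$, the second part does not contribute to $\Psi$, and
\[
\Psi(\xi,W^\circ)=p^{n(1/2+z)}\operatorname{vol}(K[0,n])\,L_v(\tfrac12+z,\pi\otimes\pi_0).
\]
Thus, on representations of conductor $\p^n$,
\begin{equation}\label{eq:new}
\LL_v=p^{n-n(z+w)}(1+p^{-1})^2J[\xi,\xi'].
\end{equation}

\subsubsection*{The case $m\ge1$}
Let $e_u$ be the projector for $\vartheta_{1,1/u}$, and let $\omega$ be as in the proof of Lemma \ref{lem:type}. By that lemma,
\[
J[e_u\xi,\xi']=\operatorname{vol}(U_m)\,h_v\,J[\xi,\xi'].
\]
The group $\bo(\p^{n-m})$ fixes $W_0$, and $\bn(\p^{-m})$ fixes $f_z^{(n)}=\omega f_z$. Hence
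\[
e_u\xi=p^{-2m}\sum_{b,b'\in\p^{-m}/\oo}\psi_v(-b-b')\,\bn(b)W_0\otimes\omega\bn(b')f_z.
\]
Sort $b$ and $b'$ by valuation. By \eqref{eq:new} we may take
\[
J_v=(1+p^{-1})^2(1-p^{-1})\sum_{0\le i,i'\le m}J(\mathcal G_i\alpha_i,\omega\mathcal G_{i'}\beta_{i'}),
\]
where $\alpha_i=\bn(\varpi^{-i})W_0\otimes\ol{W_0}$ and $\beta_i=\bn(\varpi^{-i})f_z\otimes\ol{f_{\bar w}}$.

By invariance of $J$ we can move $\omega\mathcal G_{i'}$ to the first argument. To bound the cost we must then bound $\langle\mathcal G_ix,\omega\ol{\mathcal G}_{i'}y\rangle$, for unit vectors $x,y$ as in Lemma \ref{lem:gauss}.

The second vector is fixed by $\bn(\p^{2i'-n})\supset\bn(\p^{-i})$, so we may replace $\mathcal G_ix$ by $x^*$. The vector $x^*$ is fixed by $\bo(\p^{2i})\supset\omega\bn(\p^{-i'})\omega^{-1}$, so we may replace $\ol{\mathcal G}_{i'}y$ by $y^*$. Both inclusions use $n\ge3m$.

Now decompose $x^*$ and $\omega y^*$ into $\chi$-vectors. Apply Lemma \ref{lem:decay} with $j=2i$ and $k=n-2i'$, and then Cauchy--Schwarz over $\chi$ and Lemma \ref{lem:gauss}. If $i,i'\le1$, then $d\ge\max(0,n-4)\ge n^\flat$. Otherwise only $i=i'=c(\chi)\ge2$ contributes, and \eqref{eq:square} gives $p^{-d}\ll p^{-(n-3i)}\le p^{-n^\flat}$. So each of the $(m+1)^2$ terms has cost $O(np^{-n^\flat(1/2-\theta)})$.

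\subsubsection*{The case $m=0$, $n\ge3$}
We use Nelson's projector $e=(1-e^+_{-1})(1-e^-_{n-1})$ from \cite{Nel}. By Lemma \ref{lem:type}, applied with $m=1$, it acts on $\pi^{K[0,n]}$ by $h_v(\pi)$. As before, its two factors act separately on $W_0$ and $f_z^{(n)}$. With $\omega_n=\ba(\varpi^{-n})\bw$ we may therefore take
\begin{equation}\label{eq:cubefull}
J_v=(1+p^{-1})^2J\Big((1-e^+_{-1})W_0\otimes\ol{W_0},\ \omega_n\big((1-e^+_{-1})f_z\otimes\ol{f_{\bar w}}\big)\Big).
\end{equation}
By \eqref{eq:hecke} this is a combination of the nine functions
\[
J\big(W_0^{(j)}\otimes\ol{W_0},\,f_z^{(n-j')}\otimes\ol{f_{\bar w}^{(n)}}\big),\qquad 0\le j,j'\le2,
\]
with coefficients $O(p^{-(j+j')(1/2-\theta)})$. The stabilisers are $K[0,j]$ and $K[n-j',n]$. Lemma \ref{lem:decay} with $\chi=1$ gives cost $O(np^{-n(1/2-\theta)})$.

\subsubsection*{The case $n\le2$}
The function $J[\xi,\xi']$ has cost $O(p^{-n(1/2-\theta)})$ by Lemma \ref{lem:decay}. We must subtract $\langle P_{\rm old}\Pi\xi,\Pi\xi'\rangle$. Here $P_{\rm old}$ projects onto the sum of the images of $P$ and $P'$, the averages over $K[0,n-1]$ and $K[1,n]$. We use an elementary fact. If $P_1,P_2$ project onto two unit vectors with real inner product $\rho\neq\pm1$, then $(P_1-P_2)^2/(1-\rho^2)$ projects onto their span.

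Let $n=2$, and let $P''$ be the average over $K[1,1]$. The operators $P-P''$ and $P'-P''$ live on the Steinberg-isotypic part for the quotient $\PGL_2(\oo/\p)$ of $K[1,1]$. In each copy of the Steinberg representation they project onto unit vectors with inner product $-1/p$. So
\[
P_{\rm old}=P''+\frac{(P-P')^2}{1-p^{-2}}.
\]
By \eqref{eq:hecke}, each of $P\xi$, $P'\xi$ and $P''\xi=P''P\xi$ is a combination of pure tensors of translates, with total mass $O(p^{-1/2+\theta})$. The same holds for $\xi'$. So the correction has cost $O(p^{-1+2\theta})$, as required.

Let $n=1$. Then $P_{\rm old}$ vanishes unless $\pi$ is unramified, and then it equals $(P-P')^2/(1-\rho_\pi^2)$. Let $\rho_0,\rho_z,\rho_w=O(p^{-1/2+\theta})$ belong to $\pi_0$, $\I(z)$ and $\I(w)$. We have $P\xi=\rho_z\xi_0$ and $P'\xi=\rho_0\ba(\varpi^{-1})\xi_0$. So the correction is
\[
\frac{\rho_z\rho_w+\rho_0^2-\rho_0(\rho_z+\rho_w)\rho_\pi}{1-\rho_\pi^2}\,J[\xi_0,\xi_0'].
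\]
As in \cite{ILS} we expand
\[
(1-\rho_\pi^2)^{-1}=(1+p^{-1})\sum_{k\ge0}p^{-k}\lambda_\pi(\p^{2k}).
\]
The $k$-th term is the transform of the measure that gives mass $p^{-2k}$ to each vertex at even distance at most $2k$ from $0$. So the fraction is the transform of a measure of mass $O(p^{-1+2\theta})$ on each double coset $K\ba(\varpi^j)K$. Multiplying this measure by $-(1+p^{-1})^2$ gives $\nu_v$.\qed

\section{Size of the error term}
\subsection{Proof of Theorem \ref{thm:error}(i)}
Consider a piece in Section \ref{sec:proof}, and write $\q=\mathfrak a\mathfrak b$, where $\mathfrak a$ is the product of the primes of $S_0$ with $n=1$. The pair $(\mathfrak a,\mathfrak b)$ determines the piece. In the terms $\langle TA,B\rangle$ that lead to \eqref{eq:first}, the functions $A$ and $B$ are independent of $\mathfrak a$ and spherical at $\mathfrak a$. On a spectral component $\sigma$, the part of $T$ at $\mathfrak a$ contributes the factor
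\[
\lambda_\sigma(\mathfrak a)N(\mathfrak a)^{-1/2}\prod_{v\mid\mathfrak a}(1+p^{-1}).
\]
By \eqref{eq:iwaniec} and Cauchy--Schwarz, the absolute values of these factors for $N(\mathfrak a)\le Y$ sum to $O(Y^{1/2+\eps}C(\sigma)^\eps)$. For Eisenstein $\sigma$ this is trivial.

The level of $A$ and its Sobolev norms of fixed order are $\ll(X\|g\|)^{O(1)}$, while $\|A\|_2\ll1$. By H\"older's inequality,
\[
\int C(\sigma)^{2\eps}\|A_\sigma\|^2\,d\mu_{\rm aut}(\sigma)\ll(X\|g\|)^{O(\eps)}.
\]
So \eqref{eq:first} holds for $\sum_{\mathfrak a}|\mathcal R(J_g)|$, with $q$ replaced by $X$ and the cost at $\mathfrak a$ replaced by $(X/N(\mathfrak b))^{1/2}$. Combining it with \eqref{eq:second} as before, we obtain
\[
\sum_{\q}|\E(\q)|\ll X^{3/2+O(\eps)}\sum_{\mathfrak b}N(\mathfrak b)^{-1/2}\prod_{\p^n\|\mathfrak b}p^{-\max(n,2)(1/2-\theta)}.
\]
The last sum converges because $\theta<1/4$.\qed

\subsection{Proof of Theorem \ref{thm:error}(ii)}
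We first record how to isolate one eigenvalue.

\begin{lemma}\label{lem:atom}
Let $b_n=\int b_n(\sigma)\,d\sigma$ for $n\ge3$, with $b_3(\sigma)$ and $b_4(\sigma)$ integrable. Suppose that $b_{n+1}(\sigma)+b_{n-1}(\sigma)=\lambda(\sigma)b_n(\sigma)$ for $n\ge4$, with $\lambda$ real and bounded. Let $\lambda_*=\alpha+\alpha^{-1}$ be real, with $|\alpha|\ge1$. If $b_n=O(C^n)$ for some $C<|\alpha|$, then
\[
\int_{\lambda(\sigma)=\lambda_*}\big(b_4(\sigma)-\alpha^{-1}b_3(\sigma)\big)\,d\sigma=0.
\]
\end{lemma}

\begin{proof}
For small $t\neq0$,
\[
\sum_{n\ge3}b_nt^{n-3}=\int\frac{(t^{-1}-\lambda(\sigma))b_3(\sigma)+b_4(\sigma)}{t+t^{-1}-\lambda(\sigma)}\,d\sigma.
\]
The left side is holomorphic for $|t|<1/C$, and the right side for non-real $t$ with $|t|<1$. Let $t\to\alpha^{-1}$ inside both regions, along a path with $t+t^{-1}=\lambda_*+i\eta$ and $\eta$ real. Multiply by $i\eta$ and apply dominated convergence.
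\end{proof}

Fix a finite set $S$ of primes, and let $\q=\prod_{v\in S}\p^{n_v}$ with all $n_v\ge3$. By \eqref{eq:mean}, \eqref{eq:period} and \eqref{eq:cubefull},
\[
\E(\q)=c_S\,q\,\langle A,\omega_\q B\rangle,\qquad\omega_\q=\prod_{v\in S}\omega_{n_v},\quad c_S>0.
\]
Here $A=(e_S\vph_0)\ol{\vph_0}$ with $e_S=\prod_{v\in S}(1-e^+_{-1})$, and $\ol B\in L^2_0(\X)$ is the mean of $D^{z+w}R(e_Sf_z,\ol{f_{\bar w}})$. Neither depends on the $n_v$. The function $\Eis(f_z)$ is holomorphic at $z=0$; call its value $E$. Then $\ol B$ has the same inner products with cusp forms as $(e_SE)\ol E$.

Both $A$ and $B$ are fixed by $K[0,2]$ at $v\in S$. Since $n_v\ge3$, we may replace them by their averages under $e^+_{-1}$, which are fixed by $K[1,2]$. So only those $\sigma$ contribute that have Iwahori-fixed vectors at $S$.

As a function of one exponent $n=n_v$, the number $b_n(\sigma)=q^{1/2}\langle A_\sigma,\omega_\q B_\sigma\rangle$ satisfies the recursion of Lemma \ref{lem:atom}. For unramified $\sigma_v$, with unit spherical vector $x$, this follows from $\omega_nx^{(j)}=x^{(n-j)}$ and the Hecke relation, and $\lambda(\sigma)=\lambda_\sigma(\p)$. For a Steinberg representation it holds with $\lambda(\sigma)=\pm(p^{1/2}+p^{-1/2})$.

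Let $\alpha_v$ be a Satake parameter of $\sigma_0$ with $|\alpha_v|\ge1$. If the theorem fails, then $|\alpha_{v_0}|>N(\p_{v_0})^\delta$ for some $v_0$, and we take $S\ni v_0$. Apply Lemma \ref{lem:atom} at $v_0$. The resulting integral vanishes for all values of the other exponents, so we may apply the lemma at each remaining place of $S$ in turn.

What is left is an integral over the $\sigma$ with $\sigma_v\simeq\sigma_{0,v}$ for all $v\in S$. The continuous spectrum gives this set measure zero. So we obtain a vanishing sum over the set $\Sigma_S$ of everywhere spherical cuspidal $\sigma$ with these components. We claim that its terms are a fixed non-zero multiple of
\[
c_\sigma=\langle|\vph_0|^2,\vph_\sigma\rangle\langle\vph_\sigma,|E|^2\rangle/\ell(\sigma).
\]

Fix $v\in S$. Put $\tau=p^{-1/2}\alpha_v^{-1}$ and $\rho=\rho_{\sigma_0}=(p\tau+\tau^{-1})/(p+1)$. For real combinations $y,y'$ of $x^{(1)}$ and $x^{(2)}$, a check on this basis gives
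\[
\langle y,\omega_4y'\rangle-\tau\langle y,\omega_3y'\rangle=\frac{p+1}{p(1-\tau^2)}\,\kappa(y)\kappa(y'),\qquad\kappa(y)=\langle y,x^{(2)}\rangle-\tau\langle y,x^{(1)}\rangle.
\]
So we must compute $\kappa$ on the local components of $A_\sigma$ and $B_\sigma$.

The Hecke relations determine an invariant trilinear form on translates of three spherical vectors, relative to its value when all three sit at one vertex. If two sit at the same vertex, the ratio is the spherical function of the third. At distances $1$ and $2$ this is $\rho'$ and $((p+1)\rho'^2-1)/p$, where $\rho'$ is the eigenvalue of the third vector. If the vectors sit at three consecutive vertices and have eigenvalues $\rho_1,\rho_2,\rho_3$ in that order, the ratio is $((p+1)\rho_1\rho_3-\rho_2)/p$.

Using \eqref{eq:hecke}, we find that $A_\sigma$ is $\langle|\vph_0|^2,\vph_\sigma\rangle\ell(\sigma)^{-1/2}$ times a tensor product of vectors $y$ with
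\[
\langle y,x^{(1)}\rangle=\frac{p^2-1}{p^2}(\rho-\rho_0^2),\qquad
\langle y,x^{(2)}\rangle=\frac{p+1}{p^2}\big(p\rho^2-1-(p+1)\rho\rho_0^2+2\rho_0^2\big).
\]
If $\beta^{\pm1}$ are the Satake parameters of $\pi_{0,v}$, this gives
\[
\kappa(y)=\frac{(1-\tau)^2(1-\beta^2\tau)(1-\beta^{-2}\tau)}{p(p+1)\tau^2}.
\]
This is non-zero, since $|\tau|\le p^{-1/2}$ and $|\beta^{\pm2}|\le p^{2\theta}$. The computation for $B_\sigma$ is the same with $\beta=1$. This proves the claim.

Hence $\sum_{\sigma\in\Sigma_S}c_\sigma=0$ for every $S\ni v_0$. The sum of $|c_\sigma|$ over all $\sigma$ converges by Cauchy--Schwarz. Letting $S$ increase, strong multiplicity one gives $c_{\sigma_0}=0$.

On the other hand, by \eqref{eq:unfold}, $\langle\vph_{\sigma_0},|E|^2\rangle$ is a non-zero multiple of $L(\frac12,\sigma_0)^2$. By Ichino's formula \cite{Ich} for spherical vectors, $|\langle|\vph_0|^2,\vph_{\sigma_0}\rangle|^2$ is a non-zero multiple of $L(\frac12,\sigma_0)L(\frac12,\sigma_0\otimes\mathrm{Ad}\,\pi_0)$. So $c_{\sigma_0}\ne0$, a contradiction.\qed

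\end{document}
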